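\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title[Pinned distance sets below the Falconer threshold]{The Dimension of Pinned Distance Sets below the Falconer Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A75, 28A78}

\begin{abstract}
We determine how small the pinned distance sets of an $s$-dimensional set $E\subset\R^d$ can be, for every $s\le \frac d2-\frac4{d-2}$. The least possible value of $\sup_{x\in E}\dim\Delta_x(E)$ is $0$ if $s\le\lceil d/2\rceil-1$, and is $s-\frac d2+1$ otherwise. The proof adapts the iterated radial projections of Bright--Ortiz--Zakharov, which lead to a sharp form of Bourgain's projection theorem in $\R^n$.
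\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1985, Kenneth Falconer \cite{Fal85} asked how the Hausdorff dimension of a set $E\subset\R^d$ controls the size of its distance set $\Delta(E)=\{|x-y|:x,y\in E\}$. He proved that $\dim\Delta(E)\ge\min\{\dim E-\frac{d-1}2,1\}$, and his lattice examples singled out $d/2$ as the critical dimension. Much of the later work concerns the \emph{pinned} distance sets
\[
\Delta_x(E)=\{|x-y|:y\in E\},\qquad x\in E,
\]
and can be read as estimating the following function.

\begin{definition}
Let $\mc F_d(s)$ be the infimum of $\sup_{x\in E}\dim\Delta_x(E)$ over all non-empty Borel sets $E\subset\R^d$ with $\dim E\ge s$. Throughout, $\dim$ is Hausdorff dimension.
\end{definition}

For $d=2,3$, work of Shmerkin--Wang \cite{SW} and Orponen--Shmerkin--Wang \cite{OSW} gives $\mc F_d(s)\ge\frac{s+1}{d+1}$ when $\frac{d-1}2<s\le\frac d2$. For $d\ge4$ and $s\le d/2$, the best bound we know of in the literature is due to Du, Ou, Ren and Zhang \cite{DORZ}:
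\[
\mc F_d(s)\ge\tfrac{2d+1}{d+1}\,s-(d-1).
\]
It is vacuous for $s\le\frac d2-\frac14-\frac3{8d+4}$, and equals $\frac{d+2}{2(d+1)}$ at $s=\frac d2$. For $s>d/2$ and $d=3,4$, Cs\"ornyei and Stull \cite{CS} recently proved $\mc F_d(s)\ge\frac23$. Also recently, OpenAI \cite{OAI} gave a proof of Falconer's conjecture that $\Delta(E)$ has positive measure when $\dim E>d/2$; see also \cite{ILLLR}. That theorem does not concern pins or sets of dimension below $d/2$, and we do not use it.

In this paper we compute $\mc F_d$ below the critical dimension, apart from an interval whose length tends to zero as $d$ grows.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $0\le s\le d/2$.
\begin{itemize}
\item[(i)] If $s\le\lceil d/2\rceil-1$, then $\mc F_d(s)=0$.
\item[(ii)] If $s>\lceil d/2\rceil-1$ and $(d-2s)(d-1-s)\ge4$, then
\[
\mc F_d(s)=s-\frac d2+1.
\]
\end{itemize}
\end{theorem}

The second condition in (ii) holds whenever $s\le\frac d2-\frac4{d-2}$. The range in (ii) is non-empty for even $d\ge6$ and for odd $d\ge11$. The answer is smaller than the value $2s/d$ suggested by lattices. Theorem \ref{thm:main} follows at once from a lower bound and a construction.

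\begin{theorem}\label{thm:lower}
Let $d\ge4$ and $\lceil d/2\rceil-1<s\le d/2$. Then
\[
\mc F_d(s)\ge\min\Big\{s-\frac d2+1,\ \frac{s-1}{d+1-s}\Big\}
\quad\text{and}\quad
\mc F_d(s)\ge s-\frac d2+1-\frac1{d+1-s}.
\]
\end{theorem}

\begin{theorem}\label{thm:example}
Let $d\ge3$ and $\lceil d/2\rceil-1\le s\le d/2$. Put $u=0$ if $s=\lceil d/2\rceil-1$, and $u=s-\frac d2+1$ otherwise. There is a compact set $E\subset\R^d$ with $\dim E\ge s$ such that $\dim\Delta_x(E)\le u$ for every $x\in E$.
\end{theorem}

Together with the known bound for $d=3$, these theorems show that in every dimension $d\ge3$, we have $\mc F_d(s)>0$ exactly when $s>\lceil d/2\rceil-1$. When $d$ is odd, $\mc F_d$ jumps at this point. We do not find the exact value for those $s\le d/2$ which Theorem \ref{thm:main} omits. There, our upper and lower bounds differ by at most $\frac2{d+2}$.

\subsection{Connections to projection theory}

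Bright, Ortiz and Zakharov \cite{BOZ} call a measure \emph{irreducible} if it vanishes on hyperplanes. To show that such a measure spans many flats, they project it radially from one of its own points. The image is again irreducible, and by Ren's theorem \cite{Ren} it has the same dimension, so they can induct on the ambient dimension.

We run this induction on the set of \emph{directions} in a projection problem. Projecting the directions radially from one direction $b$ corresponds to slicing the projected set by a hyperplane with normal $b$. If $b$ is itself a direction with a small projection, then the slice is larger than a generic slice.

The outcome is Theorem \ref{thm:proj}, which gives the sharp exponent for projections from $\R^n$ to lines along an irreducible $s$-dimensional set of directions. For $s\le1$, it says that a $t$-dimensional set has projections of dimension at least
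\[
\min\Big\{1,\ \frac t{n-1},\ \frac{s+t}n\Big\}.
\]
The theorems of Bourgain \cite{Bou} and He \cite{He} give $t/n+\e$ for a small unspecified $\e>0$. The sharp exponent was found by Ren and Wang \cite{RW} for $n=2$, and by Cs\"ornyei and Stull \cite{CS} for $s>n-2$; this is our base case. The discrete counterpart is the incidence theorem of Elekes and T\'oth \cite{ET}. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} obtain the full Marstrand exponent, with an application to pinned distances, under a stronger hypothesis of non-concentration at every location and scale. An arbitrary set of pins need not satisfy that hypothesis.

\subsection{Overview of the proof}

Let $k=\lceil d/2\rceil$ and $s=k-1+\sigma$. The identity $|x-y|^2-|x|^2=-2x\cdot y+|y|^2$ turns pinned distances into linear projections of a subset of a paraboloid in $\R^{d+1}$. There are two model cases.

\textbf{Case 1.} The pins are irreducible in $\R^d$. Then Theorem \ref{thm:proj} gives the exponent $\frac s{d+1-s}$ or better, which is more than we need.

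\textbf{Case 2.} The pins lie in a $k$-plane. Then distances are constant on the $(d-k-1)$-spheres around this plane, so we are projecting a set of dimension at least $t=s-(d-k-1)$ in $\R^{k+1}$. This gives the exponent $\frac{t+\sigma}2=s-\frac d2+1$.

In general, the pins that matter at scale $\de$ are irreducible inside a box whose sides lie between $\de$ and $1$. The effective ambient dimension then grows as the scale becomes finer. We split the scales into intervals, and on each one we use either Theorem \ref{thm:proj} or an $L^2$ estimate adapted to the box.

Several of the tools are borrowed. The entropy decomposition goes back to Hochman--Shmerkin \cite{HS}, and its use with branching functions to Keleti--Shmerkin \cite{KS} and Shmerkin--Wang \cite{SW}. The $L^2$ estimate is a version of Falconer's argument in \cite{Fal82}. The choice of an extremal box is in the spirit of Wang--Zahl \cite{WZ}. Our examples combine Lenz's orthogonal spheres (see \cite{Erd}) with the usual Szemer\'edi--Trotter grids.

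\subsection{Paper outline}

Section \ref{sec:measures} contains the discretized definitions, and Section \ref{sec:irreducible} proves the projection theorem. In Section \ref{sec:reduction} we reduce Theorem \ref{thm:lower} to a projection problem, which we solve in Section \ref{sec:general}. Theorem \ref{thm:example} is proved in Section \ref{sec:examples}. The appendix states the two external theorems on which we rely and derives the forms we use.

\subsection{Notation}

Outside Section \ref{sec:examples}, the scale $\de$ tends to $0$ along a sequence of dyadic numbers, and we pass to subsequences freely. Sets and measures may depend on $\de$, but they lie in a fixed ball. Exponents are fixed unless we say otherwise.

We write $A\lesssim B$ for $A\le CB$ and $A\la B$ for $A\le\de^{-o(1)}B$. The two-sided versions are $\sim$ and $\approx$. A quantity is \emph{negligible} if it is eventually at most $\de^c$ for some fixed $c>0$. A quantity which is not negligible is $\ga1$ along a subsequence.

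We write $|A|_r$ for the $r$-covering number of $A$, $A(r)$ for its $r$-neighborhood, and $\mu_A$ for the normalized restriction of $\mu$ to $A$. For $0\le\rho\le1$, let $\mc D_\rho$ be the family of dyadic cubes of side $2^{-\lfloor\rho\log_2(1/\de)\rfloor}\sim\de^\rho$, and let $[z]_\rho\in\mc D_\rho$ be the cube containing $z$. Sections are denoted by $G_a=\{z:(a,z)\in G\}$. Finally,
\[
\pi_a(z)=a\cdot z'+z_n\qquad\text{for }a\in\R^{n-1},\ z=(z',z_n)\in\R^n.
\]

\section{Irreducible measures at a single scale}\label{sec:measures}

\begin{definition}
A probability measure $\nu$ is a \emph{$(\de,s)$-measure} if $\nu(B(x,r))\la r^s$, uniformly in $x$ and $\de\le r\le1$. It is \emph{irreducible} if $\sup_H\nu(H(\de^\e))$ is negligible for each fixed $\e>0$, where $H$ ranges over affine hyperplanes.
\end{definition}

Both properties survive normalized restriction to a set of measure $\ga1$. They also survive replacing $\de$ by a larger scale $\de^{c+o(1)}$ with $c>0$.

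\begin{definition}
Let $\nu$ and $\mu$ be probability measures on $\R^{n-1}$ and $\R^n$. The pair $(\nu,\mu)$ \emph{has exponent $u$} at scale $\de$ if every Borel set $G$ with $(\nu\times\mu)(G)\ga1$ satisfies
\[
\sup_a|\pi_a(G_a)|_\de\ga\de^{-u}.
\]
\end{definition}

This property passes to subsequences. It also allows changes of variables.

\begin{lemma}\label{lem:transfer}
Suppose that $(\nu,\mu)$ has exponent $u$, and that $\nu,\mu$ are the images of probability measures $\tilde\nu,\tilde\mu$ under Borel maps $a(\cdot),z(\cdot)$. If $(\tilde\nu\times\tilde\mu)(G)\ga1$, then $\sup_x|\pi_{a(x)}(z(G_x))|_\de\ga\de^{-u}$.
\end{lemma}

\begin{proof}
For each $\de$-cube $q$ with $\nu(q)>0$, choose $x_q\in a^{-1}(q)$ such that $\tilde\mu(G_{x_q})$ is at least the average of $\tilde\mu(G_x)$ over $a^{-1}(q)$. Apply the definition to $\bigcup_q q\times\overline{z(G_{x_q})}$. Moving $a$ within $q$ changes $\pi_a(z)$ by only $O(\de)$.
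\end{proof}

\begin{remark}\label{rem:reductions}
We will use two routine reductions, for distances as well as for projections.

(a) By the selection in the last proof, we may assume that $G_a$ depends only on the $\de$-cube containing $a$. We may then average $\nu$ over these cubes, so that it has constant density on each.

(b) If $(\nu\times\mu)(G)=\eta\ga1$, then $\{a:\mu(G_a)\ge\eta/2\}$ has measure at least $\eta/2$. Once $\nu$ is restricted to this set, $G$ keeps measure $\ga1$ under any further normalized restriction of $\nu$. The same holds with the factors exchanged.
\end{remark}

\section{The irreducible case}\label{sec:irreducible}

For $0<s\le n-1$, write $s=k-1+\sigma$ with $k=\lceil s\rceil$ and $0<\sigma\le1$. Define
\[
\Phi_n(s,t)=\min\Big\{1,\ \frac t{n-k},\ \frac{t+\sigma}{n-k+1}\Big\}.
\]
Since $n-k\le n-s$ and $n-k+1=n-s+\sigma$, we have
\begin{equation}\label{eq:linear}
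\Phi_n(s,t)\ge\min\Big\{1,\frac t{n-s}\Big\}.
\end{equation}

\begin{theorem}\label{thm:proj}
Let $0<s\le n-1$ and $t>0$. If $\nu$ is an irreducible $(\de,s)$-measure on $\R^{n-1}$ and $\mu$ is a $(\de,t)$-measure on $\R^n$, then $(\nu,\mu)$ has exponent $\Phi_n(s,t)$.
\end{theorem}

The proof has two inputs, which are derived in Appendix \ref{app} from \cite{CS} and \cite{Ren}.

\begin{prop}[Base case]\label{prop:base}
Theorem \ref{thm:proj} holds when $n=k+1$.
\end{prop}

\begin{prop}[Thin tubes]\label{prop:tubes}
Let $0<s\le m-1$ and $\eta\ga1$. Let $\nu$ be an irreducible $(\de,s)$-measure on $\R^m$ with constant density on $\de$-cubes. There is a Borel set $B$ with $(\nu\times\nu)(B)\le\eta$ such that $|a-b|\ga1$ for all $(b,a)\notin B$, and
\[
\nu(T\setminus B_b)\la r^s
\]
for all $b$, all $\de\le r\le1$ and all $r$-tubes $T$ containing $b$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
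We fix $s$ and induct on $n$. Let $n\ge k+2$ and $u=\Phi_n(s,t)$. Subtracting $u$ from the inequalities $t\ge(n-k)u$ and $t+\sigma\ge(n-k+1)u$ shows that $t-u>0$ and
\begin{equation}\label{eq:recursion}
\Phi_{n-1}(s,t-u)\ge u.
\end{equation}
Suppose the theorem fails. Then, along a subsequence, there are $v<u$ and $G$ with $(\nu\times\mu)(G)\ga1$ such that $|\pi_a(G_a)|_\de\lesssim\de^{-v}$ for all $a$. By Remark \ref{rem:reductions}(a), we may assume that $\nu$ has constant density on $\de$-cubes.

\emph{Step 1: choosing a scale.} Slices of $\mu$ need not satisfy a Frostman condition, so we first make a two-ends type reduction. Let $T(a,z)=\pi_a^{-1}([\pi_a(z)]_1)$ be the $\de$-slab through $z$, and put
\[
m_\rho(a,z)=\mu\big([z]_\rho\cap T(a,z)\big).
\]
Pairs with $m_1<\de^{n+1}$ have total measure $O(\de)$. For any $\theta>0$, pairs in $G$ with $m_0<\theta\de^v$ have measure $O(\theta)$. So we may assume that $m_1\ge\de^{n+1}$ and $m_0\ga\de^v$ on $G$.

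Let $L=\lfloor\log\log(1/\de)\rfloor$, and let $\rho$ range over $L^{-1}\Z\cap[0,1]$. Dyadic pigeonholing costs a factor $O(\log(1/\de))^{L+1}\la1$, and lets us assume that $m_\rho\sim\de^{\varphi(\rho)}$ on $G$. Here $\varphi$ depends on $\de$ and satisfies
\[
\varphi(0)\le v+o(1),\qquad\varphi(\rho)\ge t\rho-o(1).
\]
Let $\alpha=\alpha(\de)$ minimize $\varphi(\rho)-(t-u)\rho$. Then
\[
t\alpha-o(1)\le\varphi(\alpha)\le v+(t-u)\alpha+o(1).
\]
Hence $\alpha\le v/u+o(1)$, and we may assume that $\alpha$ converges to a limit smaller than $1$. Put $\bar\de=\de^{1-\alpha}$. If $Q\in\mc D_\alpha$, then each slab $T(a,z)$ with $z\in G_a\cap Q$ meets $Q$ in measure $\sim\de^{\varphi(\alpha)}$. Therefore
\begin{equation}\label{eq:local-count}
|\pi_a(G_a\cap Q)|_\de\lesssim\mu(Q)\de^{-\varphi(\alpha)}\la\de^{u\alpha-v}\le\bar\de^{-v}.
\end{equation}

\emph{Step 2: slicing in a bad direction.} Let $\eta=(\nu\times\mu)(G)$. By Cauchy--Schwarz, the triples $(b,a,z)$ with $z\in G_a\cap G_b$ have measure at least $\eta^2$. Since $s\le n-2$, Proposition \ref{prop:tubes} provides a set $B$ of measure at most $\eta^2/2$. So we can fix $b$ such that
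\[
G'=\{(a,z):z\in G_a\cap G_b,\ a\notin B_b\}
\]
has measure at least $\eta^2/2$. The sets $[z]_\alpha\cap T(b,z)$ partition $\R^n$, so one of them, say $Q\cap T$, satisfies $(\nu\times\mu_{Q\cap T})(G')\ge\eta^2/2$.

Put $S=G_b\cap Q\cap T$. Then $\mu(S)\approx\de^{\varphi(\alpha)}$ and $(\nu\times\mu_S)(G')\ga1$. For $\rho\ge\alpha$ and $z\in S$, the choice of $\alpha$ gives
\[
\mu_S([z]_\rho)\la\de^{\varphi(\rho)-\varphi(\alpha)}\le\de^{(t-u)(\rho-\alpha)}.
\]
On $T$, the coordinate $z_n$ agrees up to $\de$ with a Lipschitz function of $z'$. Fix $\zeta\in S$. As $L\to\infty$, it follows that the image $\bar\mu$ of $\mu_S$ under $z\mapsto\de^{-\alpha}(z'-\zeta')$ is a $(\bar\de,t-u)$-measure on $\R^{n-1}$.

\emph{Step 3: projecting the directions from $b$.} Let $A$ be the set of $a\notin B_b$ for which $|a_i-b_i|$ is largest at $i=n-1$. After permuting coordinates, we may assume that $\nu(A)\ga1$ and $(\nu_A\times\mu_S)(G')\ga1$. Let $\bar\nu$ be the image of $\nu_A$ under the radial projection
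\[
a\longmapsto\bar a=\Big(\frac{a_i-b_i}{a_{n-1}-b_{n-1}}\Big)_{i\le n-2}\in[-1,1]^{n-2}.
\]
The preimage of an $r$-ball lies in an $O(r)$-tube through $b$. The preimage of the $r$-neighborhood of a hyperplane lies in the $O(r)$-neighborhood of a hyperplane through $b$. Thus $\bar\nu$ is an irreducible $(\bar\de,s)$-measure. Finally,
\[
\pi_a(z)-\pi_b(z)=(a_{n-1}-b_{n-1})\,\pi_{\bar a}(z').
\]
Here $|a_{n-1}-b_{n-1}|\approx1$ for $a\in A$, and $\pi_b$ is constant on $S$ up to $\de$. So \eqref{eq:local-count} gives
\[
\big|\{\pi_{\bar a}(\de^{-\alpha}(z'-\zeta')):z\in G'_a\cap S\}\big|_{\bar\de}\la\bar\de^{-v}\qquad(a\in A).
\]
But $(\bar\nu,\bar\mu)$ has exponent $u>v$ at scale $\bar\de$, by induction and \eqref{eq:recursion}. This contradicts Lemma \ref{lem:transfer}.
\end{proof}

\begin{remark}
The exponent $\Phi_n(s,t)$ cannot be increased. Write $m=n-k$ and $\Lambda_N=N^{-1}\Z\cap[0,1]$. If the third term is the minimum, take the uniform measures on
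\[
[0,1]^{k-1}\times\Lambda_M^m\quad\text{and}\quad\{0\}^{k-1}\times\Lambda_N^m\times\Lambda_{MN},
\]
with integers $M,N$ such that $M^m\sim\de^{-\sigma}$ and $MN^{m+1}\sim\de^{-t}$. If the second term is the minimum, use $[0,1]^k\times\Lambda_M^{m-1}$ and $\{0\}^k\times\Lambda_N^m$, with $N^m\sim\de^{-t}$ and $M\sim\de^{-\e}$ for a small $\e>0$. In both cases every projection has $O(MN)$ points.
\end{remark}

\section{Reducing Theorem \ref{thm:lower} to a projection problem}\label{sec:reduction}

In this section and the next, $d\ge4$, $k=\lceil d/2\rceil$ and $k-1<s\le d/2$. We write
\[
\sigma=s-k+1,\qquad\gamma=\frac d2-s,\qquad W=d+1-s.
\]
The larger of the two bounds in Theorem \ref{thm:lower} is $1-\gamma_*$, where
\[
\gamma_*=\min\Big\{\max\Big\{\gamma,\frac{2\gamma+2}W\Big\},\ \gamma+\frac1W\Big\}.
\]

\begin{theorem}[General case]\label{thm:general}
Let $\lambda,\lambda'$ be $(\de,s)$-measures on $\R^d$. If $(\lambda\times\lambda')(G)\ga1$, then
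\[
\sup_x\big|\{|x-y|^2:y\in G_x\}\big|_\de\ga\de^{-(1-\gamma_*)}.
\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:general} implies Theorem \ref{thm:lower}]
Since $\gamma_*$ is continuous in $s$, we may assume that $\dim E>s$. Frostman's lemma gives a probability measure $\lambda$ on a compact set $E'\subset E$ with $\lambda(B(x,r))\lesssim r^s$. Suppose that $\dim\Delta_x(E)<v$ for all $x\in E$, and fix $j_0\ge2$.

For $x\in E'$, the compact set $\{|x-y|^2:y\in E'\}$ has a finite cover by open intervals of lengths $2^{-j}$, $j\ge j_0$, with at most $2^{jv}$ intervals of length $2^{-j}$. The same cover works for all nearby $x$, so we can choose the covers to be constant on the parts of a finite Borel partition of $E'$.

Let $G^j$ be the set of $(x,y)\in E'\times E'$ such that $|x-y|^2$ lies in an interval of length $2^{-j}$ from the cover of $x$. These sets cover $E'\times E'$, so $(\lambda\times\lambda)(G^j)\ge j^{-2}$ for some $j\ge j_0$. Letting $j_0\to\infty$ and applying Theorem \ref{thm:general} with $\de=2^{-j}$ gives $v\ge1-\gamma_*$.
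\end{proof}

We now start the proof of Theorem \ref{thm:general}. It suffices to show that every subsequence has a further subsequence along which the conclusion holds.

\subsection{Finding an irreducible piece}

Apply both parts of Remark \ref{rem:reductions} to $\lambda$. Consider the numbers $v\ge0$ for which, along some subsequence, there are rectangular boxes $K$ of any orientation with
\[
\lambda(K)\ga1,\qquad\operatorname{vol}(K)\la\de^v.
\]
Their supremum is at most $d$, since $\lambda$ has density at most $\de^{-d}$. By a diagonal argument it is attained. Fix a subsequence and boxes which attain it.

Truncating $K$ and applying a rigid motion to both measures, we may assume that
\[
K=\prod_{i=1}^d[-w_i,w_i],\qquad w_i\lesssim1,\qquad w_i\approx\de^{p_i},\qquad0\le p_1\le\dots\le p_d.
\]
A slab of width $w$ has $\lambda$-measure $O(w/\de)$, so $p_d\le1$. Also $K$ is covered by $\la\de^{-(k-1)p_k}$ balls of radius $\de^{p_k}$. This gives $1\la\lambda(K)\la\de^{\sigma p_k}$, and hence
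\[
p_1=\dots=p_k=0.
\]
Let $\nu$ be the image of $\lambda_K$ under the map $x\mapsto a=(x_i/w_i)_{i\le d}$.

\begin{lemma}\label{lem:box}
The measure $\nu$ is irreducible.
\end{lemma}

\begin{proof}
Otherwise, for some $\e>0$ and along a subsequence, a set $H(\de^\e)\cap[-1,1]^d$ has $\nu$-measure $\ga1$. Its preimage is a convex set of $\lambda$-measure $\ga1$ and volume $\lesssim\de^\e\operatorname{vol}(K)$. By John's theorem, this set lies in a box of comparable volume. That contradicts the choice of $K$.
\end{proof}

\subsection{Lifting to the paraboloid}

Define the injective map
\[
z(y)=(-2w_1y_1,\dots,-2w_dy_d,|y|^2)\in\R^{d+1},
\]
so that $\pi_a(z(y))=|x-y|^2-|x|^2$. Let $\mu$ be the image of $\lambda'$. From now on we view $G$ as a set of pairs $(a,z)$. Then $(\nu\times\mu)(G)\ga1$, and we must bound $\sup_a|\pi_a(G_a)|_\de$ from below.

Using Remark \ref{rem:reductions}(b), we restrict $\lambda'$, and with it $\mu$, twice to sets of measure $\ga1$. First, by dyadic pigeonholing, we arrange that for some $\tau\in[0,1]$,
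\begin{equation}\label{eq:tau}
|y_d|+\de\approx\de^\tau\qquad\text{on }\supp\lambda'.
\end{equation}
Second, we make $\mu$ uniform as in \cite{KS}. That is, we discard the $\de$-cubes of mass below $\de^{d+2}$, and then pigeonhole the masses of the cubes in $\mc D_\rho$ for $\rho\in L^{-1}\Z\cap[0,1]$, from the finest scale to the coarsest. Here $L=\lfloor\log\log(1/\de)\rfloor$ as before. Along a subsequence, we obtain a non-decreasing Lipschitz function $f$ with $f(0)=0$ such that
\begin{equation}\label{eq:uniform}
\mu(Q)\approx\de^{f(\rho)}\qquad\text{uniformly for }\rho\in[0,1],\ Q\in\mc D_\rho,\ \mu(Q)>0.
\end{equation}

The coordinate $z_i$, $i\le d$, is visible at scale $\de^\rho$ only if $p_i<\rho$. We therefore define the effective dimension and the \emph{deficit} by
\[
n(\rho)=1+\#\{i:p_i<\rho\},\qquad D(\rho)=\int_0^\rho(n(r)-s)\,dr-f(\rho).
\]
Note that $k+1\le n(\rho)\le d+1$ for $\rho>0$. The next lemma is the only place where we use the curvature of the paraboloid.

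\begin{lemma}\label{lem:curvature}
For $0\le\rho\le1$,
\begin{align}
D(\rho)&\le2\gamma\rho+(\rho-p_d)_++(\rho-p_{d-1})_+,\label{eq:D1}\\
D(\rho)&\le2\gamma\rho+(\rho-p_d)_++\min\{\tau,(\rho-\tau)_+,p_d\}.\label{eq:D2}
\end{align}
\end{lemma}

\begin{proof}
Let $r=\de^\rho$ and $Q\in\mc D_\rho$. We count the $r$-cubes needed to cover the points $y\in\supp\lambda'$ with $z(y)\in Q$. Each has $\lambda'$-measure $\la r^s$. The $i$th coordinate of $z$ confines $y_i$ to $\la\de^{-\min\{p_i,\rho\}}$ intervals of length $r$.

Fix such intervals for $y_1,\dots,y_{d-2}$. The last coordinate of $z$ then confines $y_{d-1}^2+y_d^2$ to an interval of length $O(r)$. The $r$-neighborhood of this annulus has area $O(r)$, so the annulus is covered by $O(1/r)$ squares of side $r$. Hence
\[
f(\rho)\ge s\rho-\sum_{i\le d-2}\min\{p_i,\rho\}-\rho.
\]

Alternatively, fix intervals for $y_1,\dots,y_{d-1}$. Then $y_d^2$ lies in an interval of length $O(r)$, and by \eqref{eq:tau} this leaves $\la\de^{-\tau}$ intervals for $y_d$. The number of intervals is also $\la\de^{-(\rho-\tau)_+}$ by \eqref{eq:tau} alone, and it is $\la\de^{-p_d}$ by the first paragraph. Hence
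\[
f(\rho)\ge s\rho-\sum_{i\le d-1}\min\{p_i,\rho\}-\min\{\tau,(\rho-\tau)_+,p_d\}.
\]
Both claims now follow from $\int_0^\rho n=(d+1)\rho-\sum_{i\le d}\min\{p_i,\rho\}$.
\end{proof}

\section{The general case}\label{sec:general}

Let $(a,z)$ be a random pair with law $(\nu\times\mu)_G$. Write $h$ for Shannon entropy divided by $\log(1/\de)$. Along a subsequence, the limit
\[
g(\rho)=\lim_{\de\to0}\Big(\rho-h\big([\pi_az]_\rho\mid a\big)\Big)
\]
exists for all $\rho\in[0,1]$. It is non-decreasing and $1$-Lipschitz, and $g(0)=0$. Entropy is at most the logarithm of the number of values, so Theorem \ref{thm:general} will follow from
\begin{equation}\label{eq:goal}
g(1)\le\gamma_*.
\end{equation}

\subsection{Estimates on one interval of scales}

Fix $0\le\alpha<\beta\le1$ and put $\bar\de=\de^{\beta-\alpha}$. For $Q\in\mc D_\alpha$ with $\mu(Q)>0$, let $\mu^Q$ be the measure $\mu_Q$ rescaled to the unit cube.

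\begin{lemma}\label{lem:entropy}
Suppose that $(\nu,\mu^Q)$ has exponent $u$ at scale $\bar\de$, for every choice of cubes $Q=Q(\de)$. Then $g(\beta)-g(\alpha)\le(1-u)(\beta-\alpha)$.
\end{lemma}

\begin{proof}
Given $a$ and $[z]_\alpha$, there are $O(1)$ possibilities for $[\pi_az]_\alpha$. Thus
\[
h([\pi_az]_\beta\mid a)-h([\pi_az]_\alpha\mid a)\ge h([\pi_az]_\beta\mid a,[z]_\alpha)-o(1).
\]
Suppose that the right side has lower limit less than $u(\beta-\alpha)$. By Markov's inequality, there is $v<u$ such that the following event $G'$ has probability $\gtrsim1$ along a subsequence: the value taken by $[\pi_az]_\beta$ has conditional probability at least $\bar\de^v$, given $a$ and $[z]_\alpha$.

Then $|\pi_a(G'_a\cap Q)|_{\de^\beta}\lesssim\bar\de^{-v}$ for all $a$ and all $Q\in\mc D_\alpha$. Since $(\nu\times\mu)(G')\ga1$, some $Q$ has $(\nu\times\mu_Q)(G')\ga1$. This contradicts the hypothesis.
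\end{proof}

\begin{lemma}\label{lem:local}
Suppose that $n(\rho)=n$ is constant on $(\alpha,\beta)$, and that $f(\rho)-f(\alpha)\ge t(\rho-\alpha)$ on $[\alpha,\beta]$ for some $t>0$. Then
\[
g(\beta)-g(\alpha)\le(1-\Phi_n(s,t))(\beta-\alpha).
\]
\end{lemma}

\begin{proof}
For $n\le i\le d$ we have $p_i\ge\beta$, so $|x_i|\la\de^\beta$ on $K$ and $|z_i|\la\de^\beta$ on $\supp\mu$. Delete these coordinates from $a$ and $z$. This changes $\pi_a(z)$ by $\la\de^\beta$.

By \eqref{eq:uniform}, the image of $\mu^Q$ is a $(\bar\de,t)$-measure on $\R^n$. The image of $\nu$ in $\R^{n-1}$ is irreducible by Lemma \ref{lem:box}. It is also a $(\bar\de,s)$-measure, because a ball of radius $r\ge\bar\de$ pulls back to a subset of $K$ of diameter $\la r$. Now apply Theorem \ref{thm:proj} and Lemmas \ref{lem:transfer} and \ref{lem:entropy}.
\end{proof}

The second estimate allows the effective dimension to vary.

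\begin{lemma}\label{lem:L2}
If $D(\rho)\le D(\alpha)$ on $[\alpha,\beta]$, then $g(\beta)=g(\alpha)$.
\end{lemma}

\begin{proof}
Fix $Q\in\mc D_\alpha$ with $\mu(Q)>0$. Let $R=\de^{-\rho}$ with $\alpha\le\rho\le\beta$. Let $\omega$ be the image of the measure $dr\,d\nu(a)$, restricted to $R/2\le|r|\le R$, under the map $(r,a)\mapsto(ra,r)\in\R^{d+1}$. We claim that, uniformly in $\rho$,
\begin{equation}\label{eq:energy}
\int|\widehat{\mu_Q}|^2\,d\omega\la\de^{-\alpha}.
\end{equation}

Put $\ell_i=\de^{\max\{\alpha,\min\{p_i,\rho\}\}}$ for $i\le d$, and $\ell_{d+1}=\de^\alpha$. Then $\ell_i\ge1/R$ and
\[
\prod_{i=1}^{d+1}R\ell_i=\de^{-\int_\alpha^\rho n}.
\]
Let $F$ be the convolution of $\mu_Q$ with a non-negative bump function of integral $1$ at scale $c/R$. For a small constant $c$, we have $|\widehat{\mu_Q}|\lesssim|\widehat F|$ on $\supp\omega$. By \eqref{eq:uniform},
\[
\|F\|_2^2\le\|F\|_\infty\la R^{d+1}\de^{f(\rho)-f(\alpha)}.
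\]
The function $F$ is supported in an axis-parallel box with sides $\approx\ell_i$. So $F=F\psi$ for a smooth cutoff $\psi$ adapted to this box, and Cauchy--Schwarz gives $|\widehat F|^2\lesssim|\widehat F|^2*|\widehat\psi|$.

Suppose that $(ra,r)$ lies in a given translate of the dual box $\prod_i[0,1/\ell_i]$. Then $r$ lies in an interval of length $\de^{-\alpha}$. For each such $r$, the coordinate $x_i=w_ia_i$ lies in an interval of length $\la\de^{p_i+\rho}/\ell_i\le\de^{\rho-\alpha}$. As $\lambda_K$ is a $(\de,s)$-measure, the translate has $\omega$-measure $\la\de^{-\alpha+s(\rho-\alpha)}$. Summing over translates and using the rapid decay of $\widehat\psi$, we get
\[
\int|\widehat{\mu_Q}|^2\,d\omega\la\de^{-\alpha+s(\rho-\alpha)}\Big(\prod_i\ell_i\Big)\|F\|_2^2\la\de^{-\alpha-(D(\rho)-D(\alpha))}.
\]
This proves \eqref{eq:energy}.

Now sum \eqref{eq:energy} over dyadic $R$, and use $|\widehat{\mu_Q}|\le1$ for $|r|\le\de^{-\alpha}$. Comparison with the Fej\'er kernel gives
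\[
\int\sum_{I\in\mc D_\beta}\mu_Q(\pi_a^{-1}I)^2\,d\nu(a)\lesssim\de^\beta\iint_{|r|\le\de^{-\beta}}|\widehat{\mu_Q}(ra,r)|^2\,dr\,d\nu(a)\la\bar\de.
\]
By Cauchy--Schwarz, every Borel set $G'$ therefore satisfies
\[
(\nu\times\mu_Q)(G')^2\la\bar\de\,\sup_a|\pi_a(G'_a)|_{\de^\beta}.
\]
So $(\nu,\mu^Q)$ has exponent $1$ at scale $\bar\de$, and Lemma \ref{lem:entropy} applies.
\end{proof}

\subsection{Patching the intervals together}

Let $M(\rho)=\max_{[0,\rho]}D$. This function is Lipschitz and non-decreasing.

\begin{lemma}\label{lem:derivative}
For almost every $\rho\in[0,1]$, we have $g'(\rho)\le M'(\rho)/(n(\rho)-s)$.
\end{lemma}

\begin{proof}
On a component of $\{D<M\}$ with left endpoint $\alpha$, we have $D\le D(\alpha)$. So $g$ is constant there by Lemma \ref{lem:L2}.

Now let $\alpha\in(0,1)\setminus\{p_1,\dots,p_d\}$ be a point where $D=M$ and where $f$, $g$ and $M$ are differentiable. Then $D'(\alpha)=M'(\alpha)\ge0$. With $n=n(\alpha)$, this gives
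\[
t:=f'(\alpha)=n-s-M'(\alpha)\in[0,n-s].
\]
We must show that $g'(\alpha)\le1-t/(n-s)$. If $t=0$, this holds because $g$ is $1$-Lipschitz. If $t>0$, apply Lemma \ref{lem:local} with $t-\e$ in place of $t$, and with $\beta$ close to $\alpha$. Let $\beta\to\alpha$ and then $\e\to0$, and use \eqref{eq:linear}.
\end{proof}

On the initial interval, where $n(\rho)=k+1$, we need the full strength of $\Phi_{k+1}$.

\begin{lemma}\label{lem:flat}
We have $g(p_{k+1})\le\frac12M(p_{k+1})$.
\end{lemma}

\begin{proof}
Put $p=p_{k+1}$, and assume $p>0$. Since $d\ge4$, we have $p\le p_{d-1}$. So $D(\rho)\le2\gamma\rho$ on $[0,p]$ by \eqref{eq:D1}. Let $\widetilde D$ be the least concave majorant of $D$ on $[0,p]$. Then $\widetilde D(0)=0$, and every slope $m$ of $\widetilde D$ satisfies
\[
m\le2\gamma=d-2k+2-2\sigma\le2-2\sigma.
\]
For such $m$, the number $t=k+1-s-m=2-\sigma-m$ is at least $\sigma$. Therefore
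\[
1-\Phi_{k+1}(s,t)=1-\min\Big\{1,\frac{t+\sigma}2\Big\}=\frac{m_+}2.
\]

On a component $(\alpha,\beta)$ of $\{D<\widetilde D\}$, the majorant has a constant slope $m$, and $D(\rho)-D(\alpha)\le m(\rho-\alpha)$. Equivalently, $f(\rho)-f(\alpha)\ge t(\rho-\alpha)$. Lemma \ref{lem:local} then gives $g(\beta)-g(\alpha)\le\frac12m_+(\beta-\alpha)$.

At almost every point of $\{D=\widetilde D\}$, we have $D'=\widetilde D'$. Applying Lemma \ref{lem:local} to short intervals, as in the previous proof, gives $g'\le\frac12(\widetilde D')_+$ there. Altogether,
\[
g(p)\le\frac12\int_0^p(\widetilde D')_+=\frac12\max\widetilde D=\frac12M(p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $\rho>p_{k+1}$, we have $n(\rho)-s\ge k+2-s\ge2$. This quantity equals $W-1$ on $(p_{d-1},p_d]$, and $W$ on $(p_d,1]$. Lemmas \ref{lem:derivative} and \ref{lem:flat} therefore give
\begin{equation}\label{eq:master}
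g(1)\le\frac{M(p_{d-1})}2+\frac{M(p_d)-M(p_{d-1})}{W-1}+\frac{M(1)-M(p_d)}W.
\end{equation}
Since $W-1\ge d/2\ge2$, the right side is non-decreasing in each of the three values of $M$. So we may replace these values by upper bounds.

The right side of \eqref{eq:D1} is non-decreasing in $\rho$, so it also bounds $M$. Substituting it into \eqref{eq:master},
\[
g(1)\le\gamma p_{d-1}+\frac{2\gamma+1}{W-1}(p_d-p_{d-1})+\frac{2\gamma+2}W(1-p_d)\le\max\Big\{\gamma,\frac{2\gamma+2}W\Big\}.
\]
Here $\frac{2\gamma+1}{W-1}\le\frac{2\gamma+2}W$ because $W-(2\gamma+2)=s-1\ge0$.

Next put $e=(p_d-\tau)_+$. By \eqref{eq:D1}, $M(p_{d-1})\le2\gamma$. By \eqref{eq:D2},
\[
M(p_d)\le2\gamma+e,\qquad M(1)\le2\gamma+1-p_d+\min\{\tau,p_d\}=2\gamma+1-e.
\]
Substituting these bounds into \eqref{eq:master},
\[
g(1)\le\gamma+\frac e{W-1}+\frac{1-2e}W\le\gamma+\frac1W.
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Sharpness}\label{sec:examples}

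We now prove Theorem \ref{thm:example}. Let $k=\lceil d/2\rceil$ and $\sigma=s-k+1$. We split the coordinates according to three cases.
\begin{itemize}
\item[(A)] If $\sigma=0$, write $x=(x',x'')\in\R^{k-1}\times\R^{d-k+1}$. Here $u=0$.
\item[(B)] If $\sigma>0$ and $d$ is even, write $x=(x',x'')\in\R^k\times\R^k$. Here $u=\sigma$.
\item[(C)] If $\sigma>0$ and $d$ is odd, write $x=(x',x^\circ,x'')\in\R^{k-1}\times\R\times\R^{k-1}$. Here $u=\sigma+\frac12\le1$.
\end{itemize}
Let $l$ be the number of coordinates in $x''$. In cases (A) and (B), the block $x'$ has at least $s$ coordinates, and $l-1+u\ge s$.

\begin{lemma}\label{lem:lenz}
Let $q_0,q_1,\dots,q_N\subset[0,1]^d$ be dyadic cubes with sides $\ell_0$ and $\ell_1=\dots=\ell_N$. Suppose that $|x_d-y_d|\ge\theta>0$ whenever $x\in q_0$ and $y\in q_1\cup\dots\cup q_N$. For all small $\de$, there are probability measures $\lambda_i$ supported in the interiors of the cubes $q_i$ with the following properties.
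\begin{itemize}
\item[(i)] For $r\ge\de$, every ball of radius $r\ell_i$ has $\lambda_i$-measure at most $C_\theta r^s$, where $C_\theta$ depends only on $\theta$ and $d$.
\item[(ii)] For each $x\in\supp\lambda_0$, the function $y\mapsto|x-y|^2$ takes at most $C\de^{-u}$ values on $\bigcup_{i\ge1}\supp\lambda_i$, where $C$ does not depend on $x$ or $\de$.
\end{itemize}
\end{lemma}

\begin{proof}
Move the center of $q_0$ to the origin, and put
\[
\Psi(y)=(y_1,\dots,y_{d-1},|y|^2-|y'|^2).
\]
For $i\ge1$, this map is bi-Lipschitz on $q_i$, with constants depending only on $\theta$ and $d$. So the image of the interior of $q_i$ contains a closed cube $\tilde q_i$ of side $\gtrsim_\theta\ell_1$. We let $\lambda_i$ be the pullback of a product probability measure on $\tilde q_i$. Its factor in the block $y'$ is a point mass, and its factor in the first $l-1$ coordinates of $y''$ is normalized Lebesgue measure. It remains to specify the other factors and $\lambda_0$. Below, $\de\le r\le1$.

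In cases (A) and (B), the last factor is uniform on a maximal arithmetic progression with step $\ell_1\de^u$. A ball of radius $r\ell_1$ then has measure $\lesssim_\theta r^{l-1}\max\{r,\de^u\}\le r^s$. Let $\lambda_0$ be uniform on $\frac12q_0\cap\{x''=0\}$. Part (ii) follows from $|x-y|^2=|x'-y'|^2+\Psi_d(y)$, since $y'$ takes at most $N$ values.

In case (C), put $h_0=\ell_0\de^\sigma$ and $h_1=\ell_1\de^{1/2}$. Take $y^\circ$ uniform among the available points of $h_1\Z$, and the last coordinate uniform among those of $h_0h_1\Z$. A ball of radius $r\ell_1$ then has measure
\[
\lesssim_\theta r^{l-1}\max\{r,\de^{1/2}\}\max\{r,\de^u\}\le r^{l-1/2+u}=r^s.
\]
Let $\lambda_0$ be uniform on $\frac12q_0\cap\{x^\circ\in h_0\Z,\ x''=0\}$. A ball of radius $r\ell_0$ has $\lambda_0$-measure $\lesssim r^{k-1}\max\{r,\de^\sigma\}\le r^s$. Part (ii) follows from
\[
|x-y|^2-|x'-y'|^2-(x^\circ)^2=\Psi_d(y)-2x^\circ y^\circ\in h_0h_1\Z.\qedhere
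\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Call a probability measure $\mu$ on $[0,1]^d$ \emph{admissible} if it has constant density on the dyadic cubes of some generation, and $\mu(Q)\le\operatorname{side}(Q)^s$ for all dyadic cubes $Q$. Lebesgue measure is admissible.

\emph{One step.} Let $\mu$ be admissible, and let $q_0,\dots,q_N\subset\supp\mu$ be as in Lemma \ref{lem:lenz}. Suppose that
\begin{equation}\label{eq:light}
\mu(q_i)\le c_\theta\ell_i^s\qquad(0\le i\le N)
\end{equation}
for a sufficiently small constant $c_\theta>0$. Since $\mu$ has bounded density and $s<d$, this holds for all small enough cubes. Replace $\mu|_{q_i}$ by $\mu(q_i)\lambda_i$ for each $i$, and then average over dyadic $\de$-cubes, with $\de$ small.

The new measure is admissible. Indeed, only cubes inside some $q_i$ change their mass. Those of side at least $\de$ are controlled by (i) and \eqref{eq:light}, and smaller ones are then controlled because $s\le d$. The support can only shrink. By (ii), the squared distances from any point of the new support in $q_0$ to the new support in $\bigcup_{i\ge1}q_i$ are covered by $O(\de^{-u})$ intervals $I$ of length $O(\de)$. Given $\kappa>0$, we take $\de$ so small that
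\begin{equation}\label{eq:content}
\sum_I|I|^{u+\kappa}\le\kappa.
\end{equation}

\emph{One round.} Let $(H,H')$ be the pair of half-spaces $\{x_j<b\}$ and $\{x_j>b'\}$, in either order, where $1\le j\le d$ and $b<b'$ are dyadic rationals. For this round, relabel the coordinates so that $j=d$, and put $\theta=b'-b$.

Cut $\supp\mu\cap H$ into finitely many dyadic cubes satisfying \eqref{eq:light}, and let each of them play the role of $q_0$ in turn. Before each turn, cut the current support in $H'$ into equal dyadic cubes $q_1,\dots,q_N$ which satisfy \eqref{eq:light} for the current measure. A cube in $H$ is not touched before its turn, so it still satisfies \eqref{eq:light} then. At the end of the round, for every $x\in\supp\mu\cap H$, the squared distances from $x$ to $\supp\mu\cap H'$ have a cover satisfying \eqref{eq:content}.

\emph{The limit.} Starting from Lebesgue measure, perform one round for each of the countably many triples $(H,H',\kappa)$ with $\kappa\in\{1,\frac12,\frac13,\dots\}$. Let $E$ be the intersection of the supports. Any weak limit of the measures is supported on $E$ and gives mass $O(r^s)$ to $r$-balls, so $\dim E\ge s$.

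If $x\in E\cap H$, then \eqref{eq:content} holds with arbitrarily small $\kappa$, so $\dim\Delta_x(E\cap H')\le u$. Finally, $E\setminus\{x\}$ is covered by the countably many half-spaces $H'$ which are paired with some $H\ni x$. Hence $\dim\Delta_x(E)\le u$.
\end{proof}

\appendix

\section{The base case and thin tubes}\label{app}

A non-empty family of dyadic $\de$-cubes is a \emph{$(\de,s,C)$-set} if each dyadic cube of side $r\in[\de,1]$ contains at most a $Cr^s$ fraction of its members. We identify the hyperplane $\{z:\pi_a(z)=c\}$ with the point $(a,c)$. A \emph{$\de$-hyperplane} is a dyadic $\de$-cube of such parameters, and it meets a set if one of its hyperplanes does.

\begin{theorem}[{\cite[Theorem 1.1]{CS}; for $n=2$, \cite[Theorem 4.1]{RW}}]\label{thm:CS}
Let $n\ge2$, $n-2<s\le n-1$, $0<t\le n$ and $\e>0$. There is $\eta>0$ such that the following holds for small $\de$. Let $\mc P$ be a $(\de,t,\de^{-\eta})$-set of cubes in $[0,1]^n$. For each $Q\in\mc P$, let $\mc H(Q)$ be a $(\de,s,\de^{-\eta})$-set of $\sim M$ $\de$-hyperplanes meeting $Q$. Then
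\[
\Big|\bigcup_{Q\in\mc P}\mc H(Q)\Big|\gtrsim_\e M\,\de^{\e-\min\{t,\frac{s+t-(n-2)}2,1\}}.
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Let $(\nu\times\mu)(G)\ga1$. After rescaling, $\mu$ is supported in the unit cube. By Remark \ref{rem:reductions}(a), we may assume that $G_a$ depends only on the $\de$-cube containing $a$.

Dyadic pigeonholing gives a family $\mc A$ of $\de$-cubes of comparable $\nu$-mass, and a family $\mc P$ of $\de$-cubes of comparable $\mu$-mass, whose product carries measure $\ga1$ of $G$. They are a $(\de,s,\de^{-o(1)})$-set and a $(\de,t,\de^{-o(1)})$-set, respectively. Moreover, $G$ meets $\ga|\mc A||\mc P|$ of the products $q\times Q$. Keeping a $\ga1$ fraction of $\mc P$, we may assume that each $Q$ occurs in $\sim M$ of these products, where $M\ga|\mc A|$.

For each such product, choose $(a,z)\in G\cap(q\times Q)$ and put the $\de$-cube containing $(a,\pi_a(z))$ into $\mc H(Q)$. The families $\mc H(Q)$ satisfy the hypotheses of Theorem \ref{thm:CS} for every $\e>0$, once $\de$ is small. Their union has $\lesssim|\mc A|\sup_a|\pi_a(G_a)|_\de$ elements. Since $s-(n-2)=\sigma$, the proposition follows.
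\end{proof}

We state Ren's theorem with his parameter $\e$ equal to $1$, and in the case where there are no heavy plates.

\begin{theorem}[{\cite[Theorem 1.13]{Ren}}]\label{thm:Ren}
Let $1\le k\le m-1$ and $k-1<s'<s\le k$. There are $N$ and $K_0$, depending on $s',s,k$, such that the following holds for $r_0\le1$ and $K\ge K_0$. Let $\nu_1,\nu_2$ be measures of mass at most $1$ with $\sim1$-separated supports in the unit ball of $\R^m$, such that $\nu_i(B(x,r))\le r^s$ for all $r\le1$. Suppose that the $r_0$-neighborhood of every $k$-plane has $(\nu_1+\nu_2)$-measure less than $K^{-1}$. Then there is a set $B$ with $(\nu_1\times\nu_2)(B)\lesssim K^{-1}$ such that
\[
\nu_2(T\setminus B_b)\lesssim K^Nr_0^{-(s'-k+1+N)}r^{s'}
\]
for every $b\in\supp\nu_1$ and every $r$-tube $T$ through $b$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:tubes}]
Let $k=\lceil s\rceil$, fix $s'\in(k-1,s)$, and take $N$ from Theorem \ref{thm:Ren}. Fix $\e\in(0,1)$. By irreducibility, there is $c\in(0,\e)$ such that $\nu(H(\de^{\e/2}))\le\de^{2c}$ for all hyperplanes $H$ and all small $\de$. Put
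\[
r_0=\de^\e,\qquad K=\de^{-c},\qquad\ell=\de^{c/(4m)}.
\]
Cut $\supp\nu$ into cubes of side $\ell$. Put into $B$ all pairs outside $\supp\nu\times\supp\nu$, and all products of two cubes at distance less than $\ell$. These have total measure $\la\ell^s$.

Consider any other pair of cubes. A homothety, with ratio $\gtrsim1$ and $\lesssim1/\ell$, sends them to $\sim1$-separated subsets of the unit ball. Since $\nu$ has constant density on $\de$-cubes, $\nu(B(x,r))\la r^s$ for all $r>0$. So after division by a factor $\la1$, the images of the two restrictions of $\nu$ satisfy the Frostman hypothesis of Theorem \ref{thm:Ren}. They satisfy the hypothesis on $k$-planes by the choice of $c$, because $k\le m-1$. Add the preimage of the resulting exceptional set to $B$.

There are $O(\ell^{-2m})$ pairs of cubes, so
\[
(\nu\times\nu)(B)\la\ell^s+\ell^{-2m}K^{-1}=\ell^s+\de^{c/2}.
\]
This is negligible, and hence at most $\eta$ for small $\de$. Outside $B$ we have $|a-b|\ge\de^\e$. Summing the tube estimate over the cubes gives, for small $\de$,
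\[
\nu(T\setminus B_b)\le\de^{-o(1)}\ell^{-m}K^Nr_0^{-1-N}(r/\ell)^{s'}\le\de^{-(2N+3)\e}r^{s'}.
\]
As $N$ does not depend on $\e$, we can let $s'\to s$ and $(2N+3)\e\to0$ sufficiently slowly as $\de\to0$. This proves the proposition.
\end{proof}

\end{document}
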